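# The number of topological types of polynomial maps on the plane is not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(d)$ be the number of polynomial maps $\mathbb C^2\to\mathbb C^2$ of degree at most $d$, counted up to homeomorphisms of the source and the target. We prove that the function $T$ is not computable: it is Turing equivalent to the halting problem. Topological equivalence of such maps is semi-decidable, but it is undecidable, already for dominant maps that preserve one coordinate. As a consequence, every computable lower bound on $T(d)$ has an error that tends to infinity.

## 1. Introduction

Two polynomial maps $f,f':\mathbb C^2\to\mathbb C^2$ have the same *topological type*, written $f\sim f'$, if $f'\circ\varphi=\psi\circ f$ for some homeomorphisms $\varphi,\psi$ of $\mathbb C^2$. The study of this relation goes back to Thom. Fukuda [Fu] proved that polynomial functions of bounded degree have finitely many types. Aoki and Noguchi [AN] and Sabbah [Sa] proved the same for maps on the plane, and Nakai [Na] showed that it fails in three variables. We write $T(d)$ for the number of types of maps $\mathbb C^2\to\mathbb C^2$ of degree at most $d$.

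Quadratic maps were classified by Farnik and Jelonek [FJ]. El Hilany and Rose [ER] computed twelve invariants of generic maps from their Newton polygons, and deduced $T(3)\ge 26$ and $T(4)\ge 3217$. How to classify maps of arbitrary degree is the guiding question of the survey [El]. Our main result shows that no algorithm can even count the types.

**Theorem 1.1.** *The function $T$ is not computable. It is Turing equivalent to the halting problem.*

This follows from two results that point in opposite directions. Inputs of algorithms are always defined over $\overline{\mathbb Q}$. A property is *semi-decidable* if some algorithm halts exactly on the inputs that have it.

**Theorem 1.2.** *The halting problem is Turing reducible to the problem of deciding whether $f\sim f'$. This holds already for dominant maps of the form $(z_1,z_2)\mapsto(z_1,F(z_1,z_2))$.*

**Theorem 1.3.**

1. *Topological equivalence of polynomial maps $\mathbb C^2\to\mathbb C^2$ is semi-decidable.*
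2. *Given $d$, one can compute a finite list of maps of degree at most $d$ in which every type of degree at most $d$ occurs, possibly several times.*

The next consequence applies to the polyhedral bound of [ER], and to every computable refinement of it.

**Corollary 1.4.** *If $L\le T$ is a computable function, then $T(d)-L(d)\to\infty$. A sound, effectively axiomatized theory proves the value of $T(d)$ for only finitely many $d$.*

The model for results of this kind is Markov's theorem on $4$-manifolds [Ma]. The closest earlier work is that of Liberman and Teicher [LT]. Using Mihailova's subgroups [Mi], they showed that Hurwitz equivalence of arbitrary factorizations in braid groups is undecidable. Braid monodromy is closely tied to the topology of plane curves [KT, ACC], but the factorizations in [LT] are not shown to come from algebraic curves. Our task is to realize undecidability algebraically, with $\mathbb C^2$ as both source and target.

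**Remark 1.5.** We do not estimate the degrees of our examples, and we make no claim about any particular value such as $T(3)$.

### Idea of proof and organization of the paper

In §2 we encode a word of a group in a meridian of a curve on a ball quotient. Complements of totally geodesic divisors have been a source of unusual fundamental groups since Toledo [To]; see also [HW]. In §3 we pass to families of univariate polynomials with two degenerate members. These two members can be matched by monodromy if the meridian is trivial, and cannot if it has infinite order. The mechanism is a fiber product of groups, as in [Mi].

In §4 we build two maps that differ only in the multiplicities of two contracted lines, and we prove Theorem 1.2. The doubling used there is a geometric form of a familiar device for Hurwitz factorizations (see e.g. [KK]). Theorem 1.3 is proved in §5. Homeomorphisms in dimension four need not be approximable by semialgebraic ones, so we certify them through controlled homotopy equivalences. We conclude in §6.

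We use standard facts on braid groups and surfaces [FM], and effective semialgebraic geometry [BPR]. In particular, first-order conditions on semialgebraic data are decidable, and can be met over the real algebraic numbers whenever they can be met over $\mathbb R$. Triangulations, fundamental groups and induced homomorphisms are computable.

## 2. Meridians from words

Fix a torsion-free group $G=\langle a_1,\dots,a_k\mid r_1,\dots,r_l\rangle$ to whose word problem the halting problem reduces. Boone's group is an example, since it is built from a free group by HNN extensions and free products [Ro, Ch. 12]. For a word $\omega$ in the $a_i$, put
$$G_\omega:=\langle a_1,\dots,a_k,s\mid \text{each } r_j \text{ commutes with all generators},\ \ \omega s\omega^{-1}=s^2\rangle .$$

**Lemma 2.1.** *If $\omega=1$ in $G$, then $s=1$ in $G_\omega$. Otherwise all the generators of $G_\omega$ have infinite order.*

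*Proof.* In the first case $\omega$ is a product of conjugates of the $r_j^{\pm1}$. So it is central in $G_\omega$, and $s=s^2$. In the second case $G_\omega$ maps to the amalgam $G*_{\omega=b}\langle b,s\mid bsb^{-1}=s^2\rangle$, where $s$ has infinite order. The $a_i$ have infinite order because $a_i\mapsto1$, $s\mapsto0$ defines a homomorphism to $\mathbb Z$. ∎

A *triple* $(W,D,E)$ consists of a smooth connected projective surface $W$, a curve $D\subset W$ and an irreducible component $E$ of $D$, all over $\overline{\mathbb Q}$. The goal of this section is the following statement.

**Proposition 2.2.** *If $\omega\ne1$ in $G$, there are a triple $(W,D,E)$ and a homomorphism $G_\omega\to\pi_1(W\setminus D)$ that sends $s$ to a meridian of $E$, and this meridian has infinite order.*

### 2.1. Lines in a ball

Let $\mathbb B\subset\mathbb C^2$ be the unit ball with its complex hyperbolic metric. A *line* is a non-empty intersection of $\mathbb B$ with a complex line. We also use the projectively equivalent Siegel domain $\mathbb S=\{\operatorname{Re}\xi>|\eta|^2\}$. Its lines that do not end at the boundary point $\infty$ are
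$$L(c,r,\vartheta):\quad \xi=2\bar c\eta-|c|^2+r^2+\sqrt{-1}\,\vartheta .$$
On such a line $\operatorname{Re}\xi-|\eta|^2=r^2-|\eta-c|^2$, so it projects onto the disc $|\eta-c|<r$. We call $r$ its *radius*.

**Lemma 2.3.** *Let $\omega\neq1$. There is a finite set $\mathcal A$ of lines in $\mathbb B$, no two meeting on $\partial\mathbb B$ and no three concurrent in $\mathbb B$, with the following property. At each crossing $p$ one can choose $\tau_p=\mu^m\mu'$, where $\mu,\mu'$ are the two local meridians and $m\in\{1,2\}$, so that in*
$$Q(\mathcal A):=\pi_1(\mathbb B\setminus\mathcal A)/\langle\!\langle\tau_p\rangle\!\rangle$$
*all meridians have infinite order, and some homomorphism $G_\omega\to Q(\mathcal A)$ sends $s$ to a meridian.*

*Proof.* **Part 1: the lines.** Add generators equal to conjugates of the old ones, with repetitions. This presents $G_\omega$ by generators $g_1,\dots,g_n$ of infinite order, and relations of the forms $g_j=g_i^m$ (with $i\ne j$ and $m\in\{1,2\}$) and $g_{i+2}=g_{i+1}g_ig_{i+1}^{-1}$. Identify the $g_i$ with suitable standard generators of $\pi_1(\mathbb C\setminus\{1,\dots,n\})$. Each relation then reads $\mu_j=\mu_i^m$, where $\mu_i,\mu_j$ are the loops around the two ends $i,j$ of an embedded arc, based on that arc.

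In $\mathbb S$ take the vertical lines $V_i=\{\eta=i\}$. Cover each arc by a chain of an odd number of round discs whose union is a topological disc. Consecutive boundary circles cross, and other pairs of discs have disjoint closures. The first disc contains $i$, the last contains $j$, and the closed discs have no other incidence with $\{1,\dots,n\}$.

Choose lines $L_1,L_2,\dots$ over these discs. Over the common chord of two consecutive discs, the real parts of $\xi$ agree. So we can choose the $\vartheta$'s successively to make consecutive lines cross in $\mathbb S$. By imaginary translations of $\xi$, we put different chains in disjoint open slabs $\{\operatorname{Im}\xi\in I\}$. Take $\tau_p=\mu_{V_i}^m\mu_{L_1}$ at the first crossing of a chain, and $\tau_p=\mu\mu'$ at the others.

**Part 2: the relations hold.** Along the segment of $L_k$ between its two crossings, the value of $\operatorname{Re}\xi$ on $L_k$ exceeds that on $L_{k\pm1}$. Indeed, the differences are affine functions of $\eta$, non-negative at both ends and positive at one. Hence the rays $\xi+\mathbb R_{>0}$ issued from the interior of this segment meet no line. Base the meridians along these rays in the region $\operatorname{Re}\xi\gg0$. The relations $\tau_p=1$ give $\mu_{L_k}=\mu_i^{(-1)^km}$, and finally $\mu_j=\mu_i^m$. This defines the homomorphism from $G_\omega$.

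**Part 3: the meridians have infinite order.** Let $\Omega_0$ be the complement in $\mathbb S$ of the $V_i$ and of all rays $\xi-\mathbb R_{\ge0}$ issued from the other lines. Translation in $\operatorname{Re}\xi$ shows that $\eta:\Omega_0\to\mathbb C\setminus\{1,\dots,n\}$ is a homotopy equivalence. So $\pi_1(\Omega_0)$ maps to $G_\omega$.

For each chain, let $U$ be a slightly enlarged union of its discs, and let $\Omega_1$ be the part of $\mathbb S\setminus\mathcal A$ where $\eta\in U$ and $\operatorname{Im}\xi\in I$. Send a loop in $\Omega_1$ to the power of $\mu_i\in G_\omega$ with exponent
$$\operatorname{lk}(V_i)+m\operatorname{lk}(V_j)+m\sum\nolimits_k(-1)^k\operatorname{lk}(L_k),$$
where $\operatorname{lk}$ is the winding number of the equation of a line. The two homomorphisms agree on $\Omega_0\cap\Omega_1\simeq U\setminus\{i,j\}$. By van Kampen's theorem they glue, over all chains, to a homomorphism $\pi_1(\mathbb S\setminus\mathcal A)\to G_\omega$. It kills the $\tau_p$ and sends every meridian to an element of infinite order.

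Finally, the $V_i$ meet at $\infty$. To remove this, replace $\mathbb S$ by the ball $\{\operatorname{Re}\xi>|\eta|^2+\epsilon|\xi|^2\}$. Part 3 persists by restriction, and Part 2 persists for small $\epsilon$ by compactness. ∎

These properties are stable under small perturbations of $\mathcal A$. A *copy* of $\mathcal A$ is its image under an element of $PU(2,1)$.

**Lemma 2.4.** *There is $R>0$ with the following property. Let $\mathcal F$ be a non-empty finite set of lines such that*

$(*)$ *the lines of $\mathcal F$ meeting any given ball of radius $R$ belong to one copy of $\mathcal A$.*

*Then, in some ball model, there are a closed real half-space $K$ and a subset $\mathcal G\subset\mathcal F$, contained in a copy of $\mathcal A$, such that:*

1. *the closures of the lines of $\mathcal F\setminus\mathcal G$ miss $K$;*
2. *at least one line of $\mathcal G$, and all but at most one, are* inner*, that is, have closure in the interior of $K$;*
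3. *a copy of $\mathcal A$ that lies in $\mathcal F$ and has an inner line equals $\mathcal G$.*

*Proof.* Choose Siegel coordinates in which no line of $\mathcal F$ ends at $\infty$, and a line of smallest radius is $A=L(0,1,0)=\{\xi=1\}$. Put $o=(1,0)$. The set $K=\{|\xi|\le\rho\}$ is a half-space in the ball coordinates $\big(\frac{\rho-\xi}{\rho+\xi},\frac{2\sqrt\rho\,\eta}{\rho+\xi}\big)$. We choose $\rho>1$ and $R$ depending only on $\mathcal A$.

Recall that a divergent sequence $g_t\in PU(2,1)$ has a subsequence converging to a boundary point $p_+$, locally uniformly on $\overline{\mathbb B}\setminus\{p_-\}$, where $p_-=\lim g_t^{-1}(o)$. At most one line of $\mathcal A$ ends at $p_-$. All the others shrink to $p_+$ under $g_t$.

For large $\rho$, a copy of $\mathcal A$ containing $A$ has at most one line that is not inner. Otherwise there are copies $g_t\mathcal A$ with $g_tA_1=A$ for a fixed $A_1\in\mathcal A$, and with two fixed other lines whose images approach $\infty$. If a subsequence of $g_t$ converges, two lines of a copy of $\mathcal A$ meet at $\infty$, which is impossible. If $g_t$ diverges, then $p_-\in\overline{A_1}$ and $p_+\in\overline A$. So all the other lines shrink to $p_+\neq\infty$, again a contradiction.

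Fix such a $\rho$. A line that shrinks to a point of $K$ has radius tending to $0$. This has two consequences for large $R$. First, every line of radius at least $1$ whose closure meets $K$ comes within distance $R$ of $o$. Second, if a copy of $\mathcal A$ has all radii at least $1$ and has an inner line, then all its lines come within $R$ of $o$. Indeed, for a divergent sequence of such copies we would have $p_+\in K$, and some line would shrink to $p_+$.

Now let $\mathcal G$ consist of the lines of $\mathcal F$ that come within $R$ of $o$. By $(*)$ it lies in a copy of $\mathcal A$ containing $A$. The three assertions follow, the last by counting lines. ∎

### 2.2. Proof of Proposition 2.2

Realize $\mathbb B$ by the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2\,|z_0|^2$ over $\mathcal O=\mathbb Z[\sqrt2,\sqrt{-1}]$. Its Galois conjugate is definite. After a perturbation, the lines of $\mathcal A$ are $v_i^\perp$ with $v_i\in\mathcal O^3$. Enlarge $R$ so that one ball $\mathbb B_R$ of radius $R$ contains all the crossings, and the homotopies that verify the relations of $G_\omega$.

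Let $\Gamma$ be the principal congruence subgroup of large level $\nu$ in the unitary group over $\mathcal O$. It is torsion-free and cocompact [BH], so $X=\Gamma\backslash\mathbb B$ is a smooth projective surface. For large $\nu$, the ball $\mathbb B_R$ embeds in $X$.

The family $\Gamma\mathcal A$ satisfies $(*)$ for large $\nu$. Suppose that $(\gamma v_i)^\perp$ and $(\gamma'v_j)^\perp$ meet a common ball of radius $R$. The number
$$\langle\gamma v_i,\gamma'v_j\rangle-\langle v_i,v_j\rangle\in\nu\,\mathcal O$$
is bounded in terms of $R$ and $\mathcal A$. Its conjugate is bounded by Cauchy–Schwarz. So it vanishes. The translated vectors thus have the same Gram matrix as the corresponding $v_i$. The form is anisotropic over $\mathbb Q(\sqrt2,\sqrt{-1})$, so Witt's theorem gives the required isometry. In particular $\Gamma\mathcal A$ is locally finite, and only the lines of $\mathcal A$ meet $\mathbb B_R$.

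For $\mathcal F\subset\Gamma\mathcal A$, let $Q(\mathcal F)$ be the quotient of $\pi_1(\mathbb B\setminus\mathcal F)$ by the translates $\gamma\tau_p$, for all $\gamma\in\Gamma$ with $\gamma\mathcal A\subset\mathcal F$.

**Claim.** *All meridians have infinite order in $Q(\mathcal F)$.*

A relation involves only finitely many $\gamma$, so we may assume that $\mathcal F$ is finite and argue by induction. Apply Lemma 2.4, and let $\mathcal F'$ be $\mathcal F$ without its inner lines. The claim holds for $\mathcal F'$ by induction. It also holds for $\mathcal G$. Either $\mathcal G=\gamma\mathcal A$ for a unique $\gamma$, and Lemma 2.3 applies, or nothing is killed, and we use homology.

A thin slab in $\mathbb B$ around $\partial K$ is convex and meets at most one line of $\mathcal F$. The complement of that line in the slab is connected, with fundamental group trivial or generated by a meridian. Van Kampen's theorem gives a homomorphism
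$$\pi_1(\mathbb B\setminus\mathcal F)\longrightarrow Q(\mathcal G)*_ZQ(\mathcal F'),\qquad Z=1\text{ or }\mathbb Z.$$
If $\gamma\mathcal A=\mathcal G$, its crossings lie in $K$. Any other $\gamma\mathcal A\subset\mathcal F$ lies in $\mathcal F'$, and its crossings lie outside $K$. So the homomorphism factors through $Q(\mathcal F)$. Both factors inject into the amalgam, which proves the claim.

The image $D_X\subset X$ of $\mathcal A$ is an algebraic curve. Blow up the image of each crossing $p$ once or twice, so that $\tau_p$ becomes the meridian of the last exceptional curve. Let $W$ be the resulting surface, and let $D$ be the total transform of $D_X$ without these last curves. Then
$$\pi_1(W\setminus D)=\pi_1(X\setminus D_X)/\langle\!\langle\tau_p\rangle\!\rangle ,$$
and this group contains $Q(\Gamma\mathcal A)$. The homomorphism from $G_\omega$ comes from $\mathbb B_R$. Let $E$ be the component corresponding to $s$. Finally, specializing the coefficients gives a triple over $\overline{\mathbb Q}$ with the same topology. ∎

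## 3. Three polynomials over a curve

This section translates the meridian of a triple into a statement on monodromy. For a monic $P\in\mathbb C[y]$, let $\int P$ be the primitive vanishing at $0$. We call $P$ *separating* if $\int P$ takes distinct values at distinct roots of $P$, and *general* if moreover the roots are simple. A path of general polynomials moves the roots, and also the critical values of $\int P$, by isotopies. It therefore transports braids of roots, and arcs between critical values.

**Definition 3.1.** A holomorphic family $P_\kappa$ of monic polynomials has *$k$ pinches* at $\kappa=0$ if $P_0$ is separating, the roots are holomorphic in $\kappa$, and they are distinct at $0$ except for $k$ disjoint pairs, whose differences vanish to order one.

The corresponding pairs of critical values then collide to order exactly three. For small $\kappa\ne0$, the segments joining them are the *vanishing arcs*. The *local braid* is the braid of the roots around $\kappa=0$. It is pure, with linking number $1$ for the $k$ pairs and $0$ for all other pairs.

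**Lemma 3.2.** *Given finitely many monic polynomials $P$, a generic monic $S$ of large degree has simple roots, is prime to each $P$, and makes each $PS$ separating.*

*Proof.* For $a\ne b$, Hermite interpolation shows that $S(a)$, $S(b)$ and $\int_a^bPS$ are independent affine functions of $S$. A coincidence of critical values at two roots, $i$ of which are roots of $S$, thus imposes $i+1$ conditions depending on $i$ parameters. ∎

**Proposition 3.3.** *From a triple one can compute a smooth projective curve $C$, possibly disconnected, a cofinite subset $C^*$, two points $e,e'\notin C^*$, and monic polynomials $P_1,P_2,P_3$ whose coefficients are rational functions on $C$. Each $P_j$ is defined and general on $C^*$, and has one pinch at $e$ and one at $e'$. Moreover:*

* **(a)** *If the meridian of $E$ is trivial in $\pi_1(W\setminus D)$, some path in $C^*$ from near $e$ to near $e'$ carries vanishing arc to vanishing arc for every $j$.*
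* **(b)** *If it has infinite order, no such path carries local braid to local braid for every $j$.*

*Proof.* **Part 1: two polynomials on $W$.** Take a generic finite projection $\pi:W\to\mathbb P^2$ and a general point $p_0\in E$. Choose general affine coordinates $(a,b)$ centered at $\pi(p_0)$. The union of $\pi(D)$ and the branch curve has a reduced equation $h(a,b)$ that is monic in $b$, and $h(0,\cdot)$ has simple roots. Let $k(a)$ be the reduced monic polynomial vanishing at $0$ and at the roots of the discriminant of $h$. Then
$$Y_1:=\pi^{-1}\{hk\ne0\}\subset W\setminus D$$
is an unramified covering of $\{hk\neq0\}\subset\mathbb C^2$. Put
$$P_1=(y-b)\,h(a,y)\,S_1(y),\qquad P_2=(y-a)\,k(y)\,S_2(y),$$
where the $S_j$ are given by Lemma 3.2 for the specializations at $p_0$. Let $Y_1'\subset Y_1$ be the open set where both are general. Near $p_0$, both sets are the complement of the transversal curves $E$ and $\{a=0\}$. Denote the commuting local meridians of these two curves by $\mu_h$ and $\mu_a$.

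**Part 2: a third polynomial.** Let $C_0$ be a general hyperplane section through $p_0$, in a sufficiently ample embedding of $W$. By the Lefschetz theorem [FL, Thm. 1.1], applied to the projection from $p_0$, the map $\pi_1(C_0\cap Y_1')\to\pi_1(Y_1')$ is onto. Put $\Theta=C_0\setminus(D\cup Y_1')$. The curve $C_0$ meets each component of the curve $W\setminus(D\cup Y_1')$ transversally. So the loops around the points of $\Theta$ normally generate the kernel of $\pi_1(Y_1')\to\pi_1(W\setminus D)$.

Choose $u:C_0\to\mathbb P^1$ sending the points of $C_0\setminus Y_1'$ to distinct finite regular values, with $u(p_0)=0$. Let $\Sigma$ consist of $u(C_0\cap D)$ and the finite critical values of $u$. Put $Y_2=u^{-1}(\mathbb C\setminus\Sigma)$, so that $\Theta\subset Y_2\subset W\setminus D$, and
$$P_3=(y-u)\prod_{\sigma\in\Sigma}(y-\sigma)\cdot S_3(y).$$
Here $S_3$ is given by Lemma 3.2 for the specializations at $\Theta\cup\{p_0\}$. The set $Y_2'\subset Y_2$ where $P_3$ is general contains $\Theta$. On $C_0$, each $P_j$ has one pinch at $p_0$.

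Let $C\to C_0$ be the double covering defined by $\sqrt{h/u}$. It is unramified over $p_0$, whose preimages are $e$ and $e'$. Let $C^*$ be the preimage of $C_0^*=Y_1'\cap Y_2'$. Paths from near $e$ to near $e'$ correspond to loops $g$ in $C_0^*$, based near $p_0$, along which $h/u$ has odd winding number.

**Part 3: proof of (a).** Here $\mu_h$ lies in the kernel described in Part 2. So there is a product $g\in\pi_1(C_0^*)$ of conjugates of loops around points of $\Theta$, and of their inverses, that maps to $\mu_h$ in $\pi_1(Y_1')$. It maps to $1$ in $\pi_1(Y_2')$. Hence $h/u$ winds once along $g$. The small loop $\mu_h$ preserves the vanishing arcs of $P_1$ and $P_2$, and the trivial loop preserves that of $P_3$.

**Part 4: proof of (b).** Let $\mu$ be the small loop around $p_0$ in $C_0$. Suppose that the braids of $g$ and $\mu$ commute for every $j$, and forget the roots of the $S_j$.

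The projection to $a$ gives $\pi_1\{hk\ne0\}=F\rtimes F'$, with $F$ and $F'$ free. Moving one point in a punctured plane embeds its fundamental group in a braid group. So the braid monodromy of $P_2$ has kernel $F$, and that of $P_1$ is injective on $F$. Therefore $g$ commutes with $\mu=\mu_h\mu_a$ in $F\rtimes F'$. Now $\mu_a$ maps to a free generator of $F'$ and centralizes $F$, while $\mu_h$ is a free generator of $F$. It follows that $g=\mu_h^i\mu_a^{i'}$, and this also holds in the subgroup $\pi_1(Y_1)$. In the same way, $P_3$ gives $g=\mu^l$ in $\pi_1(Y_2)$.

Map both equalities to $\pi_1(W\setminus D)$, where $\mu_a=1$. We get $\mu_h^i=\mu_h^l$, so $i=l$. Thus $h/u$ has winding number $0$ along $g$, which proves (b).

All the choices above can be found by search over $\overline{\mathbb Q}$. The conditions on them are decidable, except for surjectivity on fundamental groups, which is semi-decidable. ∎

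## 4. Proof of Theorem 1.2

We keep the notation of Proposition 3.3, and refer to its two hypotheses as cases (a) and (b). The choices below are again effective by search.

### 4.1. One polynomial over a line

Choose a finite map $x:C\to\mathbb P^1$ such that $x_+=x(e)$ and $x_-=x(e')$ are distinct finite regular values, whose fibers lie in $C^*$ apart from $e$ and $e'$. Put $n_j=\deg P_j$. Choose rational functions $c_1,c_2,c_3$ on $C$ such that, on each of these two fibers, the values $c_j(p)$ are finite and distinct, and $\prod_{p,j}(y-c_j(p))^{n_j}$ is separating. It suffices to take each value much larger than the previous ones.

Call $x\in\mathbb C$ *ordinary* if it is a regular value, its fiber lies in $C^*$, and the same conditions hold on that fiber. All but finitely many values are ordinary. Define
$$P(x,z,y)=\prod_{x(p)=x}\ \prod_{j=1}^3P_j\big(p,\,y-z\,c_j(p)\big).$$
It is monic in $y$, of degree $N\ge6$, with coefficients in $\overline{\mathbb Q}(x)[z]$. Its roots form *clusters* indexed by the pairs $(p,j)$. Let $\Omega$ be the set of $(x,z)$ with $x$ ordinary and $P$ general.

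Write $c=c_j(p)$. As $z\to\infty$,
$$\int_0^{zc}P=z^{N+1}\big(v+O(1/z)\big),\qquad \int_{zc}^{zc+y}P=\lambda z^{N-n_j}\Big(\int_0^yP_j(p,\cdot)+O(1/z)\Big). \tag{1}$$
Here $\lambda\ne0$, and different clusters have different values $v$. The estimates are uniform for bounded $y$ and for $x$ in compact sets of ordinary values, and also near $x_\pm$. So for large $z$ the critical values form widely separated groups. Each group is nearly similar to the set of critical values of the corresponding $\int P_j$.

In particular $\Omega$ is non-empty, and for all but finitely many $z$ the family has three pinches at $x_+$ and at $x_-$. Take a general line $\Lambda=\{z=\alpha x+\beta\}$, with coordinate $x$. It has three pinches at $x_\pm$, and $\pi_1(\Lambda\cap\Omega)\to\pi_1(\Omega)$ is onto by Zariski's theorem.

**Lemma 4.1.** *In case (a), some path in $\Lambda\cap\Omega$ from near $x_+$ to near $x_-$ carries the three vanishing arcs to the three vanishing arcs. In case (b), no such path carries the local braid to the local braid or to its inverse, even modulo the center of the braid group.*

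*Proof.* In case (a), project the path of Proposition 3.3 by $x$, perturb it to pass through ordinary values, and fix a large $z$. By (1), it matches the vanishing arcs. Extend it to $\Lambda$ by paths running alongside the lines $x=x_\pm$, away from the finitely many bad values of $z$. These paths preserve the vanishing arcs. The resulting path is homotopic in $\Omega$ to a path in $\Lambda$.

In case (b), suppose that such a path exists. Each local braid links only three of at least fifteen pairs of strands, while the generator of the center links every pair once. So the central factor is trivial and no inversion occurs. Linked pairs go to linked pairs, hence the sheet of $e$ goes to the sheet of $e'$. The path therefore lifts to $C^*$, from near $e$ to near $e'$. Keeping only the strands of one cluster at a time contradicts Proposition 3.3(b). ∎

### 4.2. The two maps

Choose a short closed segment $[x_0-2\epsilon,x_0+2\epsilon]$ in $\Lambda\cap\Omega$, and substitute
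$$x=x_0+\epsilon(\zeta+\zeta^{-1}).$$
Each of the sheets $|\zeta|>1$ and $0<|\zeta|<1$ maps bijectively onto the complement of this segment. Write $P_\zeta$ for the resulting family. Let $Z\subset\mathbb C$ be the finite set consisting of $0$ and the preimages of $\Lambda\setminus\Omega$. Let $\zeta_1,\zeta_2$ be the preimages of $x_+$, with $|\zeta_2|>1$, and let $\zeta_3$ be the preimage of $x_-$ with $|\zeta_3|<1$.

Choose a polynomial $q_0(\zeta)$ with zero set $Z$, such that $q_0\int P_\zeta$ is a polynomial vanishing to order at least two along each line of $Z\times\mathbb C$. We require order exactly two at $\zeta_1,\zeta_2,\zeta_3$. Put
$$q=\frac{q_0}{(\zeta-\zeta_1)(\zeta-\zeta_2)},\qquad q'=\frac{q_0}{(\zeta-\zeta_1)(\zeta-\zeta_3)},$$
$$f(\zeta,y)=\Big(\zeta,\ q\int_0^yP_\zeta\Big),\qquad f'(\zeta,y)=\Big(\zeta,\ q'\int_0^yP_\zeta\Big).$$
These are dominant polynomial maps.

**Proposition 4.2.** *In case (a) we have $f\sim f'$. In case (b) we have $f\not\sim f'$.*

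*Proof in case (b).* For both maps, $Z\times\mathbb C$ is the union of the infinite fibers. Outside it, the maps fail to be locally injective exactly on the curve $\mathcal C=\{P_\zeta(y)=0\}$. An equivalence $(\varphi,\psi)$ thus preserves both sets.

The order $m$ to which the second coordinate of the map vanishes along a contracted line $\ell$ is a topological invariant. To see this, take small balls $U_1,U_2$ around two general points of $\ell$. Their images meet only at the point $f(\ell)$. Discs generating the groups $H_2(U_i,U_i\setminus\ell)$ therefore have images with a well-defined intersection number. Horizontal discs map to graphs that are tangent to order $m$, so this number is $\pm m$. Consequently $\varphi$ sends the two lines over $\zeta_1,\zeta_2$, which are those with $m=1$, to the two lines over $\zeta_1,\zeta_3$.

Now $\varphi$ acts on the exact sequence
$$1\to F_N\to\pi_1\big(\mathbb C^2\setminus(\mathcal C\cup(Z\times\mathbb C))\big)\to\pi_1(\mathbb C\setminus Z)\to1 ,$$
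where $F_N$ is free of rank $N$. So it induces an automorphism of the image $M$ of $\pi_1(\mathbb C\setminus Z)$ in $\operatorname{Out}(F_N)$. This group is the braid monodromy group of the roots, taken modulo the center of the braid group.

The loops around $\zeta_1$ and $\zeta_2$ are conjugate in $M$, because suitable representatives based at $\zeta=1$ have the same image in $\Lambda$. Hence the loops around $\zeta_1$ and $\zeta_3$ are conjugate in $M$, up to inversion. This contradicts Lemma 4.1. ∎

For case (a) we need to exchange two degenerate fibers.

**Lemma 4.3.** *Let $P_\zeta$ be a holomorphic family over a closed disc $\mathbb D$. Suppose that it is general except at two interior points, where it has three pinches, and that an embedded arc between these points matches their vanishing arcs. Put $F(\zeta,y)=(\zeta,\int_0^yP_\zeta)$. Then $F\circ\varphi=\psi\circ F$ for homeomorphisms $\varphi$ and $\psi(\zeta,w)=(\theta(\zeta),\psi_\zeta(w))$ of $\mathbb D\times\mathbb C$ such that:*

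* *both are the identity near $\partial\mathbb D\times\mathbb C$, and $\psi_\zeta(w)=w$ for large $|w|$;*
* *$\theta$ exchanges the two points and is affine near them.*

*Proof.* Let $\theta$ be a smooth half twist along the arc, affine near its ends. Let $K(\zeta)$ be the set of critical values. Join a point of $\partial\mathbb D$ to the two special points by paths that bound a triangle with the arc. Both paths transport the vanishing arcs to the same system $\mathcal V$ in the boundary fiber. The local monodromies preserve $\mathcal V$, and $\theta$ changes the paths by a Hurwitz move. So the family $K\circ\theta$ also has the system $\mathcal V$ along both paths.

Call a smooth family of $N$ points *admissible* if the points are distinct except over the two special points, near which they are holomorphic and three disjoint pairs collide to order three. The space of such germs is homotopy equivalent to the space of configurations of $N-3$ points, three of which carry an unoriented direction. Its fundamental group maps onto the stabilizer of the vanishing arcs in the braid group. Hence $K$ and $K\circ\theta$ are homotopic, through admissible families, over the two paths and two small discs at their ends. The rest of $\mathbb D$ is a cell, and configuration spaces have $\pi_2=0$. So the homotopy extends over $\mathbb D$, and can be taken smooth and constant near $\partial\mathbb D$.

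During this homotopy, the moving points satisfy $|\dot v_i-\dot v_j|\le\kappa|v_i-v_j|$ for a uniform constant $\kappa$. Extend the velocity to $\mathbb C$ by applying the formula $\min_i(\dot v_i+\kappa|w-v_i|)$ to its real and imaginary parts. Cut it off for large $|w|$ and near $\partial\mathbb D$. This vector field is continuous in the parameters and Lipschitz in $w$. Its flow gives $\psi_\zeta$ with $\psi_\zeta(K(\zeta))=K(\theta\zeta)$.

The homeomorphism $\psi$ preserves the branch curve of the finite covering $F$. It is the identity on a boundary fiber, and loops in that fiber generate the fundamental group of the complement of the branch curve. So $\psi$ lifts to the unramified part, as the identity near the boundary. The lift extends uniquely to the branched covering. ∎

*Proof of Proposition 4.2 in case (a).* Fix an embedded arc in $\Lambda\cap\Omega$ from the segment of §4.2 to $x_-$. Every homotopy class of paths from $x_+$ to the segment contains an embedded arc meeting the segment only at its end. Indeed, we can start with one such arc and drag the segment along any loop by an isotopy.

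Choose the class so that the two arcs compose to the path of Lemma 4.1. Lift the arc from $x_+$ to the outer sheet, lift the other to the inner sheet, and join them along $|\zeta|=1$. We obtain an embedded arc from $\zeta_2$ to $\zeta_3$ that matches the vanishing arcs. Apply Lemma 4.3 to a thin disc around it, and extend $\theta$, $\varphi$ and $\psi$ by the identity. For $\zeta\notin Z$ put
$$\Psi(\zeta,w)=\Big(\theta(\zeta),\ q'(\theta\zeta)\,\psi_\zeta\big(w/q(\zeta)\big)\Big).$$
The order of $q$ at each point of $Z$ equals the order of $q'$ at its image under $\theta$. So $q'(\theta\zeta)/q(\zeta)$ extends to a nowhere vanishing continuous function on $\mathbb C$. Also $\psi_\zeta(w)-w$ is bounded. Hence $\Psi$ extends to a continuous bijection of $\mathbb C^2$, which is a homeomorphism by invariance of domain. By construction $f'\circ\varphi=\Psi\circ f$. ∎

### 4.3. Conclusion

Suppose that we can decide equivalence of the maps in §4.2. Given $\omega$, run two searches in parallel. The first looks for a derivation of $\omega=1$ in $G$. The second looks for a triple with $f\not\sim f'$, together with a homomorphism $G_\omega\to\pi_1(W\setminus D)$ sending $s$ to a meridian of $E$.

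If $\omega=1$, the first search ends. The second does not, by Lemma 2.1 and Proposition 4.2. If $\omega\ne1$, only the second ends, by Propositions 2.2 and 4.2. This solves the word problem of $G$ and proves Theorem 1.2. ∎

## 5. On recognizing equivalent maps

In this section we prove Theorem 1.3. A map $k:S^4\to S^4$ is a *$\delta$-equivalence* if it has a homotopy inverse for which the tracks of both homotopies, measured in the target of $k$, have diameter less than $\delta$. We use three theorems.

* **(A)** For each $\epsilon>0$ there is $\delta>0$ such that every $\delta$-equivalence of $S^4$ is $\epsilon$-close to a homeomorphism. This is the theorem of Chapman and Ferry [CF], valid in dimension four by [Qu, FW].
* **(B)** Let $U$ be open in a manifold and let $C\subset U$ be compact. An embedding of $U$ close enough to the inclusion agrees on $C$ with a compactly supported homeomorphism close to the identity, which can be chosen to depend continuously on the embedding. Homeomorphism groups of compact manifolds are locally contractible [EK].
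* **(C)** A locally flat surface in a $4$-manifold has a normal bundle, unique up to ambient isotopy [FQ, §9.3].

### 5.1. Certificates for homeomorphisms

Theorem (A) gives no computable relation between $\epsilon$ and $\delta$. We obtain one by a gluing argument of the kind presented in [Ka].

**Lemma 5.1.** *There is a rational $\delta>0$ with the following property. Let $C\subset K$ be finite unions of cubes of a grid of mesh $\ell$ in $\mathbb R^4\subset S^4$. Let $k:S^4\to S^4$ be a homeomorphism over the $\ell$-neighborhood of $C$. Suppose that, for each cube $Q\subset K$, the map $k$ followed by the similarity taking $Q$ to the unit cube is a $\delta$-equivalence. Then there is an embedding $H:K\to S^4$ with $|k\circ H-\mathrm{id}|<\ell$ and $H=k^{-1}$ on $C$.*

*Proof.* Take $\ell=1$ and use the maximum norm. By (A), for each $Q$ there is a homeomorphism $H_Q$ whose inverse is close to $k$ over a large neighborhood of $Q$. Color the cubes by their position modulo $6$, and let $K_i$ be the union of $C$ with the cubes of $K$ of the first $i$ colors. We construct inductively an embedding $H$ of the open $2^{-i}$-neighborhood of $K_i$, with $k\circ H$ close to the identity. We start with $k^{-1}$.

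Let $Q$ have the next color. On the part of the domain within distance $2$ of $Q$, the embedding $H_Q^{-1}H$ is close to the inclusion. By (B), it agrees with a homeomorphism $\chi$ close to the identity at all points within $2^{-i-1}$ of $K_i$ and within $1$ of $Q$. Restrict $H$ to the $2^{-i-1}$-neighborhood of $K_i$, and extend it by $H_Q\chi$ to the $2^{-i-1}$-neighborhood of $Q$. Do this for all cubes of that color at once.

Two points with the same image are close to each other, so they lie in one patch. The new map is therefore injective. There are $6^4$ rounds and, up to translation, finitely many local configurations. Hence one $\delta$ works for all $K$. ∎

The algorithms below contain this single number $\delta$ as a constant.

**Definition 5.2.** A *model* is a pair $(V,\Delta)$. Here $V$ is a Zariski open subset of an iterated blow-up of $\mathbb C^2$ whose image in $\mathbb C^2$ has finite complement, and $\Delta$ is a smooth closed curve in $V$ containing the exceptional curves. An *isomorphism* of models is a homeomorphism of pairs that induces a homeomorphism of $\mathbb C^2$.

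Removing the exceptional curves from $V$ leaves $S^4$ minus a finite set. So a homeomorphism of pairs is an isomorphism exactly when it respects the exceptional curves and the end at infinity.

By semialgebraic triviality, we can compute a proper semialgebraic function $r$ on $V$, bounded below, over whose non-negative values the pair is a product. Put $V_a=\{r\le a\}$, and use the same notation for a second model $(V',\Delta')$.

Given a homeomorphism of pairs $h$, take $a\ge0$ with $V_0'\subset h(\operatorname{int}V_a)$. A *trace* of $h$ is a semialgebraic map homotopic to $h|_{V_a}$ through maps $j$ with $j^{-1}(\Delta')=\Delta$ and $j(\partial V_a)\cap V'_0=\emptyset$. From a trace one computes the action of $h$ on the ends, on the components of $\Delta$, and on $\pi_1(V\setminus\Delta)$ and $\pi_1$ of each component of $\Delta$. One also computes the lifts of $h$ to given finite coverings branched along $\Delta$ and $\Delta'$, with their action on ends and on components.

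**Proposition 5.3.** *Given two models, one can enumerate a list of traces of homeomorphisms of pairs that includes a trace of every isomorphism.*

*Proof.* **Part 1: embeddings.** Let $L=V_{a'+1}$, where $a'>a\geq 0$. Enumerate the following semialgebraic data:

* neighborhoods $N_1\Subset N_2$ of $\Delta\cap L$, and unions of grid cubes $C\subset K\subset V\setminus\Delta$ with $L\setminus N_1\subset\operatorname{int}K$ and $K\cap\overline{N_1}\subset C$;
* a continuous map $j:K\cup N_2\to V'$, injective on $N_2$, with $j^{-1}(\Delta')=\Delta$;
* a map $k$, with inverses and homotopies, as in Lemma 5.1, such that the $\ell$-neighborhood of $C$ lies in $N_2$ and $k^{-1}=j$ there.

We also ask for a number $\epsilon>0$ satisfying two conditions on the sets $O_p=k^{-1}\{|\cdot-p|<\ell\}$. For $p\in K$, the $\epsilon$-ball around $j(p)$ contains $O_p$ and lies in $V'\setminus\Delta'$. For $p\in K\setminus C$, the set $O_p$ misses $j(N_1)$. All these conditions are decidable.

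The embedding $H$ of Lemma 5.1 and $j|_{N_1}$ then glue to an open embedding $h$ of a neighborhood of $L$, with $h^{-1}(\Delta')=\Delta$. It equals $j$ near $\Delta$, and it is joined to $j$ by straight segments inside the $\epsilon$-balls.

Conversely, let $h$ be an isomorphism. Isotope it to be smooth on $\Delta$, and then, by (C), smooth near $\Delta$. A $C^1$ approximation and a further isotopy make it semialgebraic near $\Delta\cap L$. Choose $N_1,N_2$ and a fine grid. Take for $K$ the cubes that meet $L\setminus N_1$, and for $C$ those of them within $2\ell$ of $N_1$. Let $j$ approximate $h$, and let $k$ approximate the extension of $h^{-1}$ to $S^4$, with equality near $\overline{N_1}\cup C$ and near $h(C)$ respectively. This gives data as above, with $\epsilon$ as small as we wish.

**Part 2: extension to the ends.** We keep the data for which, for some $b<b'$, the values of $j$ and the bound $\epsilon$ force
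$$V_0'\Subset h(V_a)\Subset V'_b\Subset h(V_{a'})\Subset V'_{b'},$$
where each set lies in the interior of the next. The $V'_b$ are connected, so these inclusions follow from decidable inequalities on $r'\circ j$. Every isomorphism satisfies them for suitable $a,b,a',b'$.

We now use Kwun's argument [Kw]. Let $X_1,X_2,X_3$ be the successive regions between the last four sets, viewed as cobordisms of pairs. The compositions $X_1X_2$ and $X_2X_3$ are products. So $X_2$ has a left and a right inverse, and $X_2X_1$ is a product too. Therefore
$$V\cong h(V_a)(X_1X_2)(X_1X_2)\cdots=h(V_a)X_1(X_2X_1)(X_2X_1)\cdots\cong V'$$
as pairs. This homeomorphism extends $h|_{V_a}$, so it has the trace $j|_{V_a}$. ∎

### 5.2. Dominant maps

Let $f$ be dominant, and let $\mathcal B_f$ be the union of its critical values and its non-properness set. This set is a curve or is empty [Je]. It is the smallest set outside which $f$ is a covering, so equivalences preserve it.

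A curve contracted by $f$ defines a divisorial valuation on the function field of the target. By Zariski's lemma, it therefore dominates an exceptional curve of some iterated blow-up of the target. Keep exactly these exceptional curves, and delete finitely many points. We obtain a model with $V\setminus\Delta=\mathbb C^2\setminus\mathcal B_f$.

Let $\widetilde V\to V$ be the finite covering branched along $\Delta$ defined by $f$. Delete more points of $\Delta$ if necessary. Then the source of $f$, minus a finite set, is identified with the complement $\widetilde V^\circ$ of some of the curves of $\widetilde V$ over $\Delta$. We call such a model *adapted* to $f$.

**Lemma 5.4.** *We have $f\sim f'$ if and only if some adapted models admit an isomorphism, with a lift that sends $\widetilde V^\circ$ onto $\widetilde V'^{\circ}$ and respects the ends at infinity of the two sources.*

*Proof.* Such a lift extends over the missing points of the sources and gives an equivalence.

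Conversely, let $(\varphi,\psi)$ be an equivalence. Away from a finite set, $f'\circ\varphi$ is a continuous map $\widetilde V^\circ\to V'$. On a dense open subset it factors through the open map $\widetilde V^\circ\to V$. So it is constant on the fibers of this map, and it descends. Thus $\psi$ extends continuously over all but finitely many points of the exceptional curves, with finite fibers. The same holds for $\psi^{-1}$. After we delete finitely many more points of $\Delta$ and $\Delta'$, these extensions are inverse isomorphisms, and $\varphi$ gives the lift. ∎

Additional deleted points can be moved to algebraic points by isotopies of the pair, and these isotopies lift to the covering. So we may enumerate adapted models over $\overline{\mathbb Q}$. The conditions of Lemma 5.4 can be read from a trace. Proposition 5.3 now proves Theorem 1.3(1) for dominant maps.

### 5.3. Non-dominant maps

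Constant maps form one type. Any other non-dominant map is a composition $\gamma\circ g$, where $g:\mathbb C^2\to\mathbb C$ is a non-constant polynomial and $\gamma:\mathbb C\to\mathbb C^2$ is the normalization of the image curve. An equivalence consists of a homeomorphism of the target matching the image curves, and a *lift* of the induced homeomorphism $\theta$ of $\mathbb C$. By a lift we mean a homeomorphism $\varphi$ with $g'\circ\varphi=\theta\circ g$.

Extend $g$ to a morphism from a smooth projective surface to $\mathbb P^1$. Let $\Sigma\subset\mathbb C$ be a finite set, with at least two points, such that over $\mathbb C\setminus\Sigma$ this morphism is smooth and the boundary curve is unramified. Define $\Sigma'$ likewise for $g'$.

**Lemma 5.5.** *Let $\theta$ be a homeomorphism of $\mathbb C$ with $\theta(\Sigma)=\Sigma'$. The existence of a lift depends only on the isotopy class of $\theta$ relative to $\Sigma$, and it is semi-decidable.*

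*Proof.* Conjugating $g'$ if necessary, we assume that $\theta$ preserves the orientation. Blow up until the boundary and the fibers over $\Sigma\cup\{\infty\}$ have normal crossings. The real oriented blow-up of these fibers is a bundle over a sphere with holes [AC]. Its fiber is a closed surface $F$, possibly disconnected, with a finite set $H$ of points at infinity. Identify the fibers along fixed paths to the holes, and use the images of these paths under $\theta$ for $g'$.

For $c\in\Sigma$, choose a finite set $Z_c\subset g^{-1}(c)$ containing the singular points of the reduced fiber and the centers of the blow-ups. Let $A_c$ be a compact core of $g^{-1}(c)\setminus Z_c$. Near each point of $A_c$ we have $g-c=u^m$ for a local coordinate $u$. So $A_c$ is covered by a compact subsurface $F_c\subset F\setminus H$, on which the local monodromy $h_c$ acts as a deck transformation. Each component of $F\setminus F_c$ is adjacent to $F_c$. Label it *finite* or *infinite*, according as the corresponding ends of $A_c$ go to $Z_c$ or to infinity.

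These data recover $g$. Form the bundle with monodromies $h_c$. Over the circle at $c$, divide $F_c$ by $h_c$ and collapse each orbit of closed complementary components to a point. Then delete the infinite points, the points of $H$, and the circle at $\infty$. Up to shrinking the collars of the $A_c$, this is the blow-down map. The result is unchanged by isotopies of $h_c$ relative to $F_c\cup H$. Near $c$ the bundle is flat with holonomy $h_c$, so isotopies of the base relative to $\Sigma$ lift. This proves the first assertion.

It also shows that $\theta$ lifts if, for some choice of the finite sets, there are mutually isotopic homeomorphisms $\phi_c:(F,H)\to(F',H')$, for $c\in\Sigma$, such that:

$(**)$ $\phi_c(F_c)=F'_{\theta c}$, the labels are preserved, and $\phi_ch_c\phi_c^{-1}$ is isotopic to $h'_{\theta c}$ relative to $F'_{\theta c}\cup H'$.

Conversely, let $\varphi$ be a lift. Choose the finite sets and the cores to correspond under $\varphi$. Over a small circle around $c$, the lift gives a path of homeomorphisms $\phi_\lambda:(F,H)\to(F',H')$, $0\le\lambda\le1$, with $h'_{\theta c}\phi_1=\phi_0h_c$. Since $\varphi$ is continuous at the fiber over $c$, near $F_c$ all the $\phi_\lambda$ are uniformly close to one lift of $\varphi|_{g^{-1}(c)}$ to the covering surfaces. By (B), we can deform the path, keeping the relation between its ends, so that it equals this lift on $F_c$. Then $\phi_c=\phi_0$ satisfies $(**)$. The $\phi_c$ are mutually isotopic, because $\varphi$ connects them along the chosen paths.

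The real oriented blow-up is semialgebraic, so piecewise linear versions of the data can be computed from triangulations. For additional points of $Z_c$, only their number on each component matters. On surfaces, the homeomorphisms and isotopies in $(**)$ can be taken piecewise linear [Ep]. Hence they can be found by search. ∎

Enlarge $\Sigma$ so that it contains the preimages of the singular points of the image curve. Given an equivalence, we may enlarge $\Sigma$ and $\Sigma'$ further so that they correspond, and move the new points to algebraic points by isotopies. Then $V=\mathbb C^2\setminus\gamma(\Sigma)$ and $\Delta=\gamma(\mathbb C)\cap V$ form a model, and a trace determines the isotopy class of $\theta$. Proposition 5.3 and Lemma 5.5 complete the proof of Theorem 1.3(1). ∎

### 5.4. Proof of Theorem 1.3(2)

Let $U$ be an irreducible locally closed subvariety of the space of maps of degree at most $d$. Carry out the algebraic constructions of §5.2 or §5.3 for its generic member, over the algebraic closure of its function field. Compactify the model, and blow up until the complement of $V\setminus\Delta$ has normal crossings.

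This takes finitely many effective steps: factorizations, normalizations and blow-ups of points. So we can compute a smooth irreducible variety $U'$, with a dominant morphism $U'\to U$, over which all these constructions are defined and commute with specialization. After shrinking $U'$, all the compactified surfaces, their marked curves and the intersections of these curves are smooth over $U'$.

By Ehresmann's theorem, the models are then isomorphic along any path in $U'$. The coverings, the labels and the surface data of Lemma 5.5 are constant along the path. By Lemmas 5.4 and 5.5, all maps in the image of $U'$ are equivalent. Add one of them, defined over $\overline{\mathbb Q}$, to the list. Then repeat the procedure on the complement of the image, which has smaller dimension. ∎

## 6. Proof of Theorem 1.1 and Corollary 1.4

Run the algorithm of Theorem 1.3(1) for $n$ steps on all pairs from the list of Theorem 1.3(2). Let $T_n(d)$ be the number of classes of the equivalence relation generated by the pairs recognized so far. This number is computable, non-increasing in $n$, and eventually equal to $T(d)$. Hence an oracle for the halting problem computes $T$.

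Conversely, suppose that we are given $f$ and $f'$, and the value $T(d)$ for some $d\ge\deg f,\deg f'$. Wait until $T_n(d)=T(d)$. At that moment the list is completely classified. Then search for members of the list equivalent to $f$ and to $f'$. This decides whether $f\sim f'$. By Theorem 1.2, an oracle for $T$ solves the halting problem. This proves Theorem 1.1.

The same argument shows that no algorithm can enumerate correct pairs $(d,T(d))$ for infinitely many $d$. This is the second assertion of Corollary 1.4. For the first, suppose that $c=\liminf(T-L)$ is finite. Then $L(d)+c\le T(d)$ for all $d\geq d_0$, with equality infinitely often. Searching for $d\ge d_0$ and $n$ with $T_n(d)=L(d)+c$ would enumerate infinitely many correct pairs, a contradiction. ∎

## References

[AC] N. A'Campo, La fonction zêta d'une monodromie, *Comment. Math. Helv.* 50 (1975).

[ACC] E. Artal Bartolo, J. Carmona Ruber, J. I. Cogolludo Agustín, Braid monodromy and topology of plane curves, *Duke Math. J.* 118 (2003).

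[AN] K. Aoki, H. Noguchi, On topological types of polynomial map germs of plane to plane, *Mem. School Sci. Eng. Waseda Univ.* 44 (1980).

[BH] A. Borel, Harish-Chandra, Arithmetic subgroups of algebraic groups, *Ann. of Math.* 75 (1962).

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, Springer, 2006.

[CF] T. A. Chapman, S. Ferry, Approximating homotopy equivalences by homeomorphisms, *Amer. J. Math.* 101 (1979).

[EK] R. D. Edwards, R. C. Kirby, Deformations of spaces of imbeddings, *Ann. of Math.* 93 (1971).

[El] B. El Hilany, Around the topological classification problem of polynomial maps: a survey, arXiv:2501.03828.

[Ep] D. B. A. Epstein, Curves on 2-manifolds and isotopies, *Acta Math.* 115 (1966).

[ER] B. El Hilany, K. Rose, The polyhedral type of a polynomial map on the plane, arXiv:2402.08993.

[FJ] M. Farnik, Z. Jelonek, On quadratic polynomial mappings of the plane, *Linear Algebra Appl.* 529 (2017).

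[FL] W. Fulton, R. Lazarsfeld, Connectivity and its applications in algebraic geometry, in Lecture Notes in Math. 862, Springer, 1981.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.

[Fu] T. Fukuda, Types topologiques des polynômes, *Publ. Math. IHÉS* 46 (1976).

[FW] S. Ferry, S. Weinberger, Curvature, tangency, and controlled topology, *Invent. Math.* 105 (1991).

[HW] W. Hu, P. Wu, Projective surfaces with infinite fundamental group and trivial profinite completion, arXiv:2611.17847.

[Je] Z. Jelonek, The set of points at which a polynomial map is not proper, *Ann. Polon. Math.* 58 (1993).

[Ka] V. Kapovitch, Perelman's stability theorem, arXiv:math/0703002.

[KK] V. Kharlamov, Vik. S. Kulikov, On braid monodromy factorizations, arXiv:math/0302113.

[KT] Vik. S. Kulikov, M. Teicher, Braid monodromy factorizations and diffeomorphism types, *Izv. Math.* 64 (2000).

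[Kw] K. W. Kwun, Uniqueness of the open cone neighborhood, *Proc. Amer. Math. Soc.* 15 (1964).

[LT] E. Liberman, M. Teicher, The Hurwitz equivalence problem is undecidable, arXiv:math/0511153.

[Ma] A. A. Markov, Insolubility of the problem of homeomorphy, *Proc. Int. Congress Math.*, 1958.

[Mi] K. A. Mihailova, The occurrence problem for direct products of groups, *Dokl. Akad. Nauk SSSR* 119 (1958).

[Na] I. Nakai, On topological types of polynomial mappings, *Topology* 23 (1984).

[Qu] F. Quinn, Ends of maps III: dimensions 4 and 5, *J. Differential Geom.* 17 (1982).

[Ro] J. Rotman, *An Introduction to the Theory of Groups*, 4th ed., Springer, 1995.

[Sa] C. Sabbah, Le type topologique éclaté d'une application analytique, *Proc. Sympos. Pure Math.* 40, Part 2 (1983).

[To] D. Toledo, Projective varieties with non-residually finite fundamental group, *Publ. Math. IHÉS* 77 (1993).
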